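\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title[Isentropes with Dense Hyperbolicity]{Isentropes of Real Polynomials in Which Hyperbolic Maps Are Dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the space of real polynomials with real critical points, a level set of topological entropy is called an isentrope.
In response to a question of Thurston, Kozlovski conjectured that hyperbolic maps are dense in no isentrope of entropy strictly between $0$ and $\log d$, where $d\ge3$ is the degree.
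This conjecture is disproved.
For cubics with positive leading coefficient and $2\le s<3$, hyperbolic maps are dense at entropy $\log s$ exactly when $s^n(3-s)=2$ for some $n\ge1$.
In every degree, density at entropy $\log s\ge\log 2$ forces $s$ to be a Pisot number.
\end{abstract}
\maketitle

\section{Introduction}

The level sets of topological entropy in families of interval maps have been studied since the work of Milnor and Thurston~\cite{MT}.
Much is known about their topology.
Our subject is the distribution of hyperbolic maps inside a single level set.

Let $I=[0,1]$ and $d\ge3$.
Denote by $\cP_d$ the space of real polynomials $f$ of degree~$d$ with $f(I)\subseteq I$, $f(\partial I)\subseteq\partial I$, and $d-1$ distinct critical points in $(0,1)$.
It has two components, $\cP_d^+$ and~$\cP_d^-$, according as $f$ increases or decreases at~$0$.
The \textbf{isentropes} $\cP_d(h)$ and $\cP_d^\pm(h)$ consist of the maps in these spaces with entropy~$h$.
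They are nonempty for $0\le h\le\log d$.
A~map is \textbf{hyperbolic} if every critical orbit converges to a cycle with multiplier in $(-1,1)$.

The sets $\cP_d^\pm(h)$ are connected \cite{MTr,BS}, and hyperbolic maps are dense among real polynomials~\cite{KSS2}.
Thurston asked whether there is a dense set of $h\in[0,\log d]$ for which hyperbolic maps are dense in~$\cP_d(h)$; see \cite[Question~1]{K}.
Kozlovski~\cite{K} found an obstruction to such density, and conjectured that density fails for every $d\ge3$ and every $h\in(0,\log d)$.

We show that the conjecture is false.
For $\cP_3^+$ we find all the exceptions with $h\ge\log2$; they form a sequence tending to~$\log3$.
In every degree, we show that the exceptions with $h\ge\log 2$ form a nowhere dense set.

The method starts from the treatment of critical itineraries by Barnsley, Steiner and Vince~\cite{BSV}.
They recover a map with constant slope~$\beta$ and one discontinuity~$p$ by reading its two critical itineraries as expansions, $p=\langle\mathbf a\rangle_\beta=\langle\mathbf b\rangle_\beta$, and they show that this reading loses information only when a critical itinerary of the resulting map is periodic.
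For continuous maps of a fixed slope, each critical itinerary likewise gives a linear equation for the parameters.
At the exceptional slopes the two critical itineraries of a cubic have a common tail, so that one equation controls both critical points.
At other slopes we separate the critical points by reading the same equations at Galois conjugates and non-archimedean places.
Further sources are discussed in Section~\ref{sec:earlier}.

\section{Zigzags and their critical itineraries}

Fix $s>1$, $k\ge3$ and a sign $\epsilon=\pm1$, and put $\epsilon_j=(-1)^j\epsilon$.
A~vector $b=(b_0,\dots,b_{k-1})\in\R^k$ defines \textbf{branches} $B_j(x)=\epsilon_jsx+b_j$.
For $1\le i<k$, let $c_i$ be the point where $B_{i-1}$ and $B_i$ agree, and let $v_i=(b_{i-1}+b_i)/2$ be their common value.
Both are linear in~$b$.
If $c_1<\dots<c_{k-1}$, the branches form a continuous map $T:\R\to\R$ with turning points~$c_i$ and $k$ laps, numbered from~$0$.
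We call $T$ a \textbf{zigzag} of slope~$s$ and sign~$\epsilon$.

Laps are taken to be closed.
An \textbf{itinerary} of $x$ is any word $\omega=\omega_0\omega_1\cdots$ such that $T^l(x)$ lies in lap~$\omega_l$ for all~$l$, and similarly for polynomials.
With this convention, a limit of itineraries of converging points under converging maps is an itinerary of the limit.
If the orbit of~$x$ is bounded, then
\begin{equation}\label{e:value}
x=\langle\omega\rangle_{s,b}:=-\sum_{l=0}^\infty\frac{\epsilon_{\omega_0}\cdots\epsilon_{\omega_l}\,b_{\omega_l}}{s^{l+1}}.
\end{equation}
The itineraries of the $v_i$ are the \textbf{critical itineraries}.

A~zigzag is \textbf{anchored} if $T(I)\subseteq I$, $T(\partial I)\subseteq\partial I$, and its turning points lie in $(0,1)$.
Its \textbf{defects} are $t_i=1-v_i$ at maxima and $t_i=v_i$ at minima.
With $t_0=t_k=0$, the part of lap~$j$ in~$I$ has length $(1-t_j-t_{j+1})/s$, so
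\begin{equation}\label{e:defects}
t_1+\dots+t_{k-1}=(k-s)/2.
\end{equation}
Conversely, nonnegative defects with this sum define an anchored zigzag, provided that these lengths are positive.
The outer branches $B_0$ and $B_{k-1}$ do not depend on the defects.

\begin{definition}\label{d:blocking}
A~zigzag $T$ is \textbf{blocking} if the following properties hold.
\begin{enumerate}
\item\label{i:trap} Some compact interval $K$, with all turning points in its interior, satisfies $T(K)\subseteq\Int K$.
\item\label{i:land} For each $i\ge2$, the orbit of $v_i$ meets a turning point, and the first one it meets is~$c_2$.
\item\label{i:free} The orbit of $v_1$ meets no turning point.
\item\label{i:rigid} Let $W_i$ be the composition of branches that takes $v_i$ to $c_2$ in~(\ref{i:land}). The equations $W_i(v_i)=c_2$, $2\le i<k$, regarded as linear equations for~$b$, have a solution space of dimension two.
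\end{enumerate}
\end{definition}

The vectors $(\alpha b_j+(1-\epsilon_js)\beta)_j$, which come from the changes of coordinate $x\mapsto\alpha x+\beta$, always form a two-dimensional space of solutions.
Property~(\ref{i:rigid}) says that there are no others.

\section{Main results}

For $n\ge1$, let $s_n$ be the positive root of $s^n=2(1+s+\dots+s^{n-1})$.
Equivalently, $s_n>1$ and $s_n^n(3-s_n)=2$.
Thus $s_1=2$, $s_2=1+\sqrt3$, $s_3\approx2.9196$, and $s_n\uparrow3$.
The following theorem is proved in Sections~\ref{sec:merge} and~\ref{sec:three}.

\begin{theorem}\label{t:cubic}
Let $\log2\le h<\log3$.
Hyperbolic maps are dense in $\cP_3^+(h)$ if and only if $h=\log s_n$ for some $n\ge1$.

If $n$ is even, they are dense in the whole of $\cP_3(\log s_n)$.
\end{theorem}

Hence Kozlovski's conjecture fails whether the two signs are taken separately or together.
The next theorem, proved in Section~\ref{sec:large}, limits its failure in all degrees.
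A~\textbf{Pisot number} is a real algebraic integer $s>1$ whose other conjugates lie in the open unit disc.

\begin{theorem}\label{t:pisot}
Let $d\ge3$, $(d,\epsilon)\ne(3,-)$, and $\log2\le h<\log d$.
If hyperbolic maps are dense in $\cP_d^\epsilon(h)$, then $e^h$ is a Pisot number.
\end{theorem}

The Pisot numbers form a countable closed set~\cite{Sa}, which gives the following.

\begin{corollary}
For every $d\ge3$, the set of $h\in[\log2,\log d]$ for which hyperbolic maps are dense in $\cP_d(h)$ is nowhere dense.
In particular, the answer to Thurston's question is negative.
\end{corollary}

\begin{remark}
We do not decide whether any Pisot number less than $d$ occurs when $d\ge4$, and we do not classify the isentropes of $\cP_3^-$ alone.
Entropies below $\log2$ are not considered.
\end{remark}

\begin{example}[A Pisot number that does not occur]
The root $s\approx2.359$ of $s^3=2s^2+2$ is a Pisot number.
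For the zigzags $T_\delta$ of Section~\ref{sec:three}, the two critical orbits merge after three steps whenever $\delta$ is small.
Nevertheless $T_\delta$ is blocking for $\delta=2/(1+s+s^2)$, by the proof of Lemma~\ref{l:nonunit}.
So merging on an interval of parameters does not suffice for density.
\end{example}

\section{Polynomials and zigzags}

\subsection{Known results}
We use the following facts.

\begin{enumerate}
\item[(A)] The entropy of a continuous piecewise monotone map is the exponential growth rate of its lap numbers, and equals $\log s$ for slopes $\pm s$, $s>1$~\cite{MSz}.
Entropy is continuous on polynomial self-maps of $I$ of bounded degree \cite{MSz,Y}.
For $f\in\cP_d(\log s)$ with $s>1$, there are a continuous nondecreasing surjection $\pi:I\to I$ and a continuous piecewise linear map $g:I\to I$ with slopes $\pm s$ such that $\pi f=g\pi$~\cite{MT}.
We call $(\pi,g)$ a \textbf{model} of~$f$.
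On each lap of~$f$, the function $\pi f\mp s\pi$ is constant, with the upper sign on increasing laps.

\item[(B)] For $f\in\cP_d$, every non-repelling cycle in $I$ has a point that is joined to a critical point by an interval of points asymptotic to the cycle~\cite{Si}.
If all cycles in $I$ are repelling, every nondegenerate subinterval of $I$ has an iterate containing a critical point, since $f$ has no wandering intervals \cite[Chapters II and~IV]{MS}.

\item[(C)] Let $F:I\to I$ be continuous, with $d$ strictly monotone laps and $F(\partial I)\subseteq\partial I$.
Suppose that $F$ has no wandering intervals, that every periodic attractor has a turning point in its immediate basin, and that every periodic turning point is attracting.
Then $F$ is \textbf{combinatorially equivalent} to some $f\in\cP_d$: an increasing bijection matches their turning points and conjugates the two maps on the forward and backward orbits of these points \cite[Theorems II.4.1 and~II.6.4]{MS}.

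\item[(D)] Every real polynomial is a limit of hyperbolic real polynomials of the same degree, where critical orbits may also tend to infinity~\cite{KSS2}.
If two maps in $\cP_d$ have only repelling cycles in~$I$ and are conjugate by an increasing homeomorphism of~$I$, then they are equal.
This is quasiconformal rigidity~\cite{KSS1} combined with the absence of invariant line fields~\cite{Sh}.
\end{enumerate}

\begin{lemma}\label{l:model}
Let $(\pi,g)$ be a model of $f\in\cP_d(\log s)$.
\begin{enumerate}
\item[(i)] If $x$ is asymptotic to a cycle~$C$, then some iterate of $\pi(x)$ lies in~$\pi(C)$. The map $\pi$ is constant on every interval of such points.
\item[(ii)] If $\partial I$ and the turning points of $g$ lie in a forward invariant set of $q$ points, then $s$ is an eigenvalue of a zero-one matrix of size $q-1$. In particular, $s$ is an algebraic integer if $f$ is hyperbolic.
\end{enumerate}
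\end{lemma}

\begin{proof}
We have $|g(y)-g(p)|=s|y-p|$ for $y$ near any given~$p$, so an orbit of~$g$ that is asymptotic to a cycle lands on it.
Only countably many points do so, and $\pi$ maps intervals to intervals.
This proves~(i).
In~(ii), the lengths of the $q-1$ complementary intervals form an eigenvector of their transition matrix, with eigenvalue~$s$.
The last assertion follows from~(i).
\end{proof}

\begin{lemma}\label{l:real}
An anchored zigzag with $d$ laps and slope $s$ is combinatorially equivalent on~$I$ to a map in $\cP_d(\log s)$.
\end{lemma}

\begin{proof}
Replace every point that lands on a periodic turning point by a copy of $[-1,1]$, scaled so that the lengths are summable.
Map each copy into the next by $u\mapsto\pm u^2$ at turning points and by $u\mapsto\pm u$ elsewhere, with the signs that make the new map $F$ continuous.
The centres of the copies follow the original orbits, so $F$ is combinatorially equivalent to the zigzag.
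The interiors of the copies are attracted to periodic turning points.

An interval that is not contained in a copy projects to a nondegenerate interval.
Two iterates of the projection contain the same turning point in their interiors, so the interval does not wander.
It does not lie in a basin either, by the argument for Lemma~\ref{l:model}(i).
Thus (C) applies.
Combinatorial equivalence preserves lap numbers, hence entropy.
\end{proof}

\subsection{The obstruction}
The next lemma is a version of Kozlovski's obstruction~\cite{K}.
We prove it in a form that allows the degree to exceed the number of laps.

\begin{lemma}\label{l:block}
Let $T$ be a blocking zigzag with $k$ laps, slope~$s$ and sign~$\epsilon$.
Then hyperbolic maps are not dense in $\cP_k^\epsilon(\log s)$, nor in either of $\cP_d^\pm(\log s)$ for any $d>k$.
\end{lemma}

\begin{proof}
Preimages of turning points are dense in~$K$, so we may assume that both endpoints of $K$ are such preimages.
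Add $d-k$ turning points outside~$K$, so close to~$K$ that their values lie in $\Int K$.
If $d>k$, we obtain either sign by placing one or none of them on the left.
For the new zigzag, the preimage of an interval containing $K$ is again such an interval.
Hence the points with bounded orbit form a compact interval, and rescaling it to~$I$ makes the zigzag anchored.
Let $f_0\in\cP_d(\log s)$ be given by Lemma~\ref{l:real}.

Let $f\in\cP_d(\log s)$ be close to~$f_0$, with model $(\pi,g)$.
We show that $f$ is not hyperbolic.
Write $c_1^f,\dots,c_{k-1}^f$ for the critical points corresponding to the turning points of~$T$.
An endpoint of~$K$ corresponds to a point that reaches one of the $c_i^{f_0}$.
At the first such time the derivative of the iterate is nonzero, so this relation persists for~$f$.
We obtain an interval $K_f$ with $f(K_f)\subseteq K_f$ whose endpoints land on points~$c_i^f$.
It contains all critical values of~$f$, and its critical points are exactly the~$c_i^f$.

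The interval $\pi(K_f)$ is nondegenerate.
Indeed, if it were a point~$y$, then $\pi$ would collapse every lap between two critical points, and so send all critical points to~$y$.
This would give $|g(x)-y|=s|x-y|$ on~$I$, which is impossible.

On the $j$th lap of $f|K_f$ write $\pi f=\epsilon_js\pi+\tilde b_j$, so that $c_i(\tilde b)=\pi(c_i^f)$.
The point $c_2^{f_0}$ is periodic and superattracting.
A~fixed interval $U$ around it therefore lies in the basin of an attracting cycle for all $f$ near~$f_0$, and $\pi$ is constant on~$U$.
For $i\ge2$, the point $f(c_i^f)$ reaches $U$ through the laps prescribed by~$W_i$.
So $\tilde b$ solves the equations in property~(\ref{i:rigid}), and $\tilde b_j=\alpha b_j+(1-\epsilon_js)\beta$ for some $\alpha,\beta$.
If $\alpha=0$, then $|g(x)-\beta|=s|x-\beta|$ on the invariant interval $\pi(K_f)$, which is again impossible.
Since $\pi(c_i^f)=\alpha c_i+\beta$, we get $\alpha>0$, and $g=ATA^{-1}$ on $\pi(K_f)$ with $A(x)=\alpha x+\beta$.

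Suppose that $c_1^f$ converges to an attracting cycle~$C$; then $C\subseteq K_f$.
The interval given by~(B) contains a point $c_i^f$ or an endpoint of~$K_f$, and $\pi$ is constant on it.
In either case $\pi(C)$ contains some $A(c_i)$.
By Lemma~\ref{l:model}(i), the $g$-orbit of $A(c_1)$ lands on $\pi(C)$.
This contradicts property~(\ref{i:free}).
\end{proof}

\section{Merging critical itineraries}\label{sec:merge}

In this section $s=s_n$, and either $\epsilon=+$, or $\epsilon=-$ and $n$ is even.
By~\eqref{e:defects}, the anchored zigzags with three laps form a family $g_t$, $0\le t\le s^{-n}$, with defects $t_1=s^{-n}-t$ and $t_2=t$.
If $(\pi,g)$ is a model of $f\in\cP_3^\epsilon(\log s)$, then $g$ fixes or exchanges $0$ and~$1$ and is not monotone.
So it has three laps, it is one of the~$g_t$, and $\pi$ sends the critical points of~$f$ to its turning points.

\subsection{The common tail}
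Call $t$ \textbf{periodic} if $g_t$ has a periodic turning point.

\begin{lemma}\label{l:merge}
\begin{enumerate}
\item[(i)] We have $g_t^n(v_1)=g_t^n(v_2)$ for all~$t$. If $0<t<s^{-n}$, neither $v_1$ nor $v_2$ lies in the middle lap.
\item[(ii)] A~word $\omega$ with $\omega_0\ne1$ is an itinerary of $v_2$ for at most one~$t$.
\item[(iii)] The periodic parameters form a dense subset of $(0,s^{-n})$. For each of them, both critical orbits land on one cycle, which contains a turning point.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The outer laps in $I$ have lengths $(1-t_1)/s$ and $(1-t_2)/s$, and $s^nt_1+s^nt_2=1$.
For $l\le n$ we therefore have $s^lt_1\le1-t_2$ and $s^lt_2\le1-t_1$, strictly if $t_1,t_2>0$.
For $\epsilon=+$ this gives
\[
g_t^l(v_1)=1-s^lt_1,\qquad g_t^l(v_2)=s^lt_2\qquad(0\le l\le n),
\]
and the two values agree at $l=n$.
For $\epsilon=-$, both orbits alternate between the outer laps.
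The steps with odd $l\le n-1$ require $s^lt_i<1-t_i$, which holds since $s^{-1}+s^{-n}<1$.
Thus $g_t^n(v_1)=s^nt_1=1-s^nt_2=g_t^n(v_2)$.

(ii) As functions of~$t$, the numbers $b_0$ and $b_2$ are constant, $b_1$ has slope~$\pm2$, and $v_2$ has slope~$\pm1$.
By~\eqref{e:value}, the slope of $\langle\omega\rangle_{s,b}$ has modulus at most $2/(s^2-s)\le1$.
Modulus $1$ would require $s=2$ and $\omega_l=1$ for all $l\ge1$.
But then $\epsilon=+$ and the signs in the series alternate.
So the affine equation $\langle\omega\rangle_{s,b}=v_2$ has only one solution.

(iii) The last assertion follows from~(i).
For $t\in\{0,s^{-n}\}$, both critical orbits land on~$\partial I$, so $t$ is not periodic.
If $g_t^l(v_2)=c_i$ for some $l\ge n$, then $g_t^l(v_i)=c_i$ by~(i), and $t$ is periodic.
On an interval free of periodic parameters, $g_t^l(v_2)$ therefore stays in one lap for each $l\ge n$.
The same is true for $l<n$ by the proof of~(i), contradicting~(ii).
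\end{proof}

\subsection{Periodic critical itineraries}
The surgery in the next proof is the straightening argument of Douady and Hubbard~\cite{DH}.
It allows us to treat all maps over a periodic parameter at once, including the parabolic ones.

\begin{lemma}\label{l:per}
If $f\in\cP_3^\epsilon(\log s)$ has a model $(\pi,g_t)$ with $t$ periodic, then $f$ is a limit of hyperbolic maps in $\cP_3^\epsilon(\log s)$.
\end{lemma}

\begin{proof}
Write $g=g_t$ and $J_x=\pi^{-1}(x)$.
Let $O\subset(0,1)$ be the finite union of the orbits of $v_1$ and~$v_2$.
We first show that $J_x$ is nondegenerate for $x\in O$.
If $c$ is a periodic turning point and $J_c$ were a point, it would be a superattracting periodic point of~$f$, contrary to Lemma~\ref{l:model}(i).
As $f(J_x)\subseteq J_{g(x)}$, all fibres over the cycle of $c$ are nondegenerate.
The other points $x\in O$ are not turning points, so $f(J_x)=J_{g(x)}$ for them, and the claim follows.

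By the Weierstrass theorem, there is a real polynomial $Q$ with $(f+Q)(J_x)\subseteq\Int J_{g(x)}$ for all $x\in O\cup\{c_1,c_2\}$.
Let $\eta>0$ be small.
By convexity, $f+\eta Q$ maps each such $J_x$ into $J_{g(x)}$, at distance at least a positive constant times~$\eta$ from the boundary.
Its two critical points in~$I$ are within $O(\eta)$ of those of~$f$, and its values at the old and new critical points differ by $O(\eta^2)$.
Hence the corresponding critical values lie in $\Int J_{v_1}$ and $\Int J_{v_2}$.

Choose $r>1$ with $|f(z)|>3|z|$ for $|z|\ge r$.
Let $\chi$ be a smooth real radial function equal to $1$ on $|z|\le r$ and to $0$ on $|z|\ge2r$.
For small~$\eta$, the map $F_\eta=f+\eta\chi Q$ is quasiregular of degree three and commutes with complex conjugation.
Its Beltrami coefficient is $O(\eta)$ and is supported on an annulus that each orbit visits at most once.
Pulling back the standard structure from a neighbourhood of infinity gives a symmetric invariant Beltrami coefficient of norm $O(\eta)$.
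The quasiconformal map $\Phi_\eta$ that integrates it and fixes $0,1,\infty$ tends to the identity as $\eta\to0$.
So $f_\eta=\Phi_\eta F_\eta\Phi_\eta^{-1}$ is a real cubic tending to~$f$.

The strict inclusions above hold for $f_\eta$ and the intervals $\Phi_\eta(J_x)$.
They are open conditions, so by~(D) they hold for a hyperbolic real cubic arbitrarily close to~$f_\eta$.
The points of $\partial I$ are repelling for~$f$, by (B) and Lemma~\ref{l:model}(i), and the critical values of $f$ lie in $(0,1)$.
An affine change of coordinate close to the identity therefore puts this hyperbolic cubic in~$\cP_3^\epsilon$.
We have found hyperbolic maps $\tilde f\in\cP_3^\epsilon$ arbitrarily close to~$f$, and intervals $\tilde J_x$ close to~$J_x$, $x\in O$, whose union contains both critical values and which satisfy $\tilde f(\tilde J_x)\subseteq\tilde J_{g(x)}$.

Let $\log\tilde s$ be the entropy of~$\tilde f$, and let $(\tilde\pi,\tilde g)$ be a model.
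By~(A), $\tilde s$ is close to $s\ge2$.
Let $\ell_x$ be the length of $\tilde\pi(\tilde J_x)$.
Then $\ell_{g(x)}\ge\tilde s\ell_x/2$ if $x$ is a turning point, and $\ell_{g(x)}\ge\tilde s\ell_x$ otherwise.
No turning point is mapped to a turning point, by Lemma~\ref{l:merge}(i), and $\tilde s^2>2$.
So $\ell_x=0$ on the cycle, and then on all of~$O$.
Now Lemma~\ref{l:model}(ii) applies to~$\tilde g$ with $q\le|O|+4$.
It leaves finitely many possibilities for~$\tilde s$, whence $\tilde s=s$ when $\tilde f$ is close enough to~$f$.
\end{proof}

\subsection{Non-periodic critical itineraries}

\begin{lemma}\label{l:aper}
If $f\in\cP_3^\epsilon(\log s)$ has a model $(\pi,g_t)$ with $t$ not periodic, then $f$ is a limit of hyperbolic maps in $\cP_3^\epsilon(\log s)$.
\end{lemma}

\begin{proof}
By (B) and Lemma~\ref{l:model}(i), all cycles of $f$ in~$I$ are repelling.
If a fibre of~$\pi$ were nondegenerate, two of its iterates would contain the same critical point, by~(B), and $t$ would be periodic.
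So $\pi$ is a conjugacy.
By~(D), $f$ is the only map in $\cP_3^\epsilon(\log s)$ with model~$g_t$.

Take periodic parameters $\tau_j\to t$, and let $f_j\in\cP_3^\epsilon(\log s)$ be combinatorially equivalent to~$g_{\tau_j}$.
Each $f_j$ is hyperbolic by Lemma~\ref{l:merge}(iii).
After passing to a subsequence, $f_j$ converges to a polynomial~$f_\infty$, and the common itineraries of the second critical values of $f_j$ and $g_{\tau_j}$ converge to a word $\omega$ with $\omega_0\ne1$.
By~(A), $f_\infty$ has entropy $\log s$.
It is thus not monotone, and lies in~$\cP_3^\epsilon$.
The word $\omega$ is an itinerary of $v_2$ both for $g_t$ and for the model of~$f_\infty$.
By Lemma~\ref{l:merge}(ii), that model is~$g_t$, so $f_\infty=f$.
\end{proof}

\section{Blocking zigzags with three laps}\label{sec:three}

From now on $s$ is an algebraic integer, and $[n]:=1+s+\dots+s^{n-1}$.
An embedding $x\mapsto x'$ of $\Q(s)$ in $\mathbb C$ is \textbf{expanding} if $|s'|>1$ and \textbf{contracting} if $|s'|<1$.
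If some embedding has $|s'|=1$, then $1/s$ is a conjugate of~$s$, and $s$ is a unit.
For $a\in\Q(s)$, a subset of $a\Z[s]$ that is bounded under all embeddings is finite.
We fix an extension $|\cdot|_2$ of the $2$-adic absolute value to~$\Q(s)$.
Since $[n+1]-s[n]=1$, at least one of $|[n]|_2$ and $|[n+1]|_2$ equals~$1$.

In this section $2<s<3$.
For $0<\delta<3-s$, consider the zigzag of sign~$+$ given by
\[
T_\delta(x)=\begin{cases}sx+\delta&\text{if }sx+\delta\le1,\\ |sx+\delta-2|&\text{if }sx+\delta\ge1.\end{cases}
\]
It has $v_1=1$ and $v_2=0$, and maps $I$ to itself and $\partial I$ into $(0,1)$.
So property~(\ref{i:trap}) holds with $K$ slightly larger than~$I$.
Composing $l$ branches gives
\begin{equation}\label{e:iterate}
T_\delta^l(x)=\sigma s^lx+S\delta+2R,\qquad S=\sigma s^{l-1}\pm s^{l-2}\pm\dots\pm1,
\end{equation}
where $\sigma=\pm1$ and $R$ is a polynomial in $s$ with coefficients in $\{0,\pm1\}$.
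As $s>2$,
\begin{equation}\label{e:S}
\sigma S\ge s^{l-1}\,\frac{s-2}{s-1}>0.
\end{equation}
If $0$ is periodic, it follows that $\delta\in\Q(s)$ and that the single equation in property~(\ref{i:rigid}) is nontrivial.
Therefore $T_\delta$ is blocking if $0$ is periodic and $T_\delta^l(1)\notin\{0,1\}$ for all $l\ge1$.

Put $\delta_n=2/[n]$.
If $\delta=\delta_n<3-s$, then $0$ has the cycle $0,[1]\delta,\dots,[n-1]\delta$.
Its last point is $c_2<1$, and its other points lie in the interior of lap~$0$.

\subsection{Slopes that are not units}

\begin{lemma}\label{l:nonunit}
If $s$ is not a unit and is not one of the $s_n$, then some $T_{\delta_n}$ is blocking.
\end{lemma}

\begin{proof}
Assume that none is.
Choose a non-archimedean absolute value $|\cdot|_*$ on $\Q(s)$ with $|s|_*<1$, and let $\mathcal O$ be its valuation ring.
Each $[j]$ with $j\ge1$ is a unit of~$\mathcal O$.

Let $\delta=\delta_n<3-s$ and $y_l=T_\delta^l(1)$.
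Then $|\delta|_*=|2|_*$, $\delta-2\in2s\mathcal O$, and $y_l\in\pm s^l+2\mathcal O$.
An equality $y_l=1$ with $l\ge1$ would give $-1=sy_{l-1}+\delta-2\in s\mathcal O$.
So the orbit of $1$ must enter the cycle of~$0$, say first at $y_m=[j]\delta$ with $j<n$.
Here $j\ge1$, because the only preimage of $0$ in $I$ is in the cycle.
The preimage of $[j]\delta$ in lap $0$ is in the cycle too, so $sy_{m-1}+\delta-2=\pm[j]\delta$.
The left side lies in $\pm s^m+2s\mathcal O$.
We have shown that
\begin{equation}\label{e:entry}
y_m=[j]\delta\quad\text{for some }1\le j<n,\qquad\text{where }|s|_*^m=|2|_*.
\end{equation}
In particular, $m$ does not depend on~$n$.

Take infinitely many $n$ for which the first $m$ steps use the same branches.
By~\eqref{e:iterate}, $A+S\delta_n=[j]\delta_n$ with $A=\sigma s^m+2R\in2\mathcal O$ and $S$ fixed, and with $j$ depending on~$n$.
So $2[j]/[n]\to A$ in~$\R$.
If $A\ne0$, then $A=2s^{-i}$ for some $i\ge1$, contradicting $A\in2\mathcal O$.
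Thus $A=0$ and $S=[j]$, which forces $j\le m$.
Since $[m]-S\in2\mathcal O$, while $|[m]-[j]|_*=|s|_*^j>|2|_*$ for $j<m$, we get $S=[m]$.
Hence all $m$ branches are increasing, that is, $y_l=sy_{l-1}+\delta-2a_l$ with $a_l\in\{0,1\}$ and $a_m=1$.
Letting $n\to\infty$, we obtain $\xi_0,\dots,\xi_m\in I$ with
\[
\xi_0=1,\qquad\xi_l=s\xi_{l-1}-2a_l,\qquad\xi_m=0,\qquad\text{so}\quad s^m=2\sum_{l=1}^ma_ls^{m-l}.
\]
As $s\ne s_m$, some $a_l$ with $l<m$ vanishes.
Then $(s-1)[m]+1=s^m\le2[m]-2s$, so $\delta_m<3-s$.

Now take $n=m$ and $\delta=\delta_m$.
Let $j$ be as in~\eqref{e:entry}, and put $i=m-j$.
Write $y_l=\pm(sy_{l-1}+\delta-2e_l)$ with $e_l\in\{0,1\}$, and let $M\subseteq\{1,\dots,m\}$ be the set of steps with the minus sign.
Then $y_l-sy_{l-1}-\delta+2e_l$ equals $2y_l$ for $l\in M$ and $0$ otherwise.
Summing with weights $s^{m-l}$ and using $[m]\delta=2$ gives
\begin{equation}\label{e:digits}
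\sum_{l=1}^m(e_l-a_l)s^{m-l}=\frac{s^j[i]}{[m]}+\sum_{l\in M}y_ls^{m-l}.
\end{equation}
The right side is positive and lies in $s^j+s^m\mathcal O=s^j+2\mathcal O$.
An integer polynomial in $s$ of degree less than $m$ lies in $2\mathcal O$ only if all its coefficients are even, as its lowest odd coefficient shows.
So the left side equals~$s^j$, with $e_i=1$, $a_i=0$, and $e_l=a_l$ for $l\ne i$.

By induction, $y_l=\xi_l+[l]\delta$ and $l\notin M$ for $l<i$.
As $[i]\delta<1$, we have $i\in M$ and $y_i=2-\xi_i-[i]\delta$.
Equation~\eqref{e:digits} becomes
\begin{equation}\label{e:Sigma}
\Sigma:=\sum_{l\in M,\ l>i}y_ls^{m-l}=s^j\Big(\xi_i-1+\frac{[i]}{[m]}\Big)\le\frac{s^j[i]}{[m]}<1.
\end{equation}
Suppose that $l\in M$ with $i<l<m$, and let $q\le m$ be the next index with $e_q=1$.
Then $s^{q-l}y_l+[q-l]\delta-2=\pm y_q$, with the minus sign only if $q\in M$.
This gives $\Sigma\ge2-[q-l]\delta>1$, which is false.
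Hence $\Sigma\in\{0,y_m\}$, and $|\Sigma|_*\in\{0,|2|_*\}$.
On the other hand,
\[
\xi_i-1+\frac{[i]}{[m]}=(\xi_i-s^i)+\frac{s^m[i]}{[m]},
\]
and $\xi_i-s^i\in2s\mathcal O$ because $a_i=0$.
By~\eqref{e:Sigma}, $|\Sigma|_*=|s|_*^j\,|2|_*$, a contradiction.
\end{proof}

\subsection{Slopes that are units}

\begin{lemma}\label{l:target}
Let $J\subset(0,3-s)$ be a nondegenerate compact interval, and let $q:J\to I$ be continuous.
For every large $N$, there is $\delta\in J$ with $T_\delta^N(0)=q(\delta)$.
\end{lemma}

\begin{proof}
Let $\varphi_N(\delta)=T_\delta^N(0)$.
By~\eqref{e:S}, its variation on $J$ is at least a positive constant times~$s^N$, and hence so is its number of affine pieces.
If $\varphi_{N+1}(J)\ne I$, each piece of $\varphi_N$ splits into at most two pieces of~$\varphi_{N+1}$.
As $s>2$, we have $\varphi_N(J)=I$ for some~$N$.
Then $s\varphi_N(\delta)+\delta$ takes values below $1$ and above~$2$, so $\varphi_{N+1}(J)=I$, and so on.
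The intermediate value theorem finishes the proof.
\end{proof}

\begin{lemma}\label{l:unit}
If $s$ is a unit, then some $T_\delta$ is blocking.
\end{lemma}

\begin{proof}
We distinguish two cases.
\begin{enumerate}
\item[(a)] If $1/s$ is a conjugate of~$s$, put $p=1$, $\theta=2$, and $\kappa_r=-\sum_{i=1}^r(-s)^{-i}$.
\item[(b)] Otherwise, fix $p$ with $\theta:=\delta_p<3-s$, and put $\kappa_r=[p]\sum_{i=1}^rs^{-ip}$.
\end{enumerate}
Let $q_r(\delta)=(\theta-\delta)\kappa_r$, so that $q_0=0$.
Then $q_r\in I$ and $T_\delta^p(q_r)=q_{r-1}$.
In case~(a) this holds for all~$\delta$, through the middle branch.
In case~(b) it holds for $\delta$ slightly less than~$\theta$, since $T_\delta^p(x)=|s^px-[p](\theta-\delta)|$ for small $x\ge0$.

By Lemma~\ref{l:target}, for each $r$ there are $N$ and $\delta=\theta_r$ with $T_\delta^N(0)=q_r(\delta)$ and $|[N+pr]|_2=1$.
In case~(b) we choose them with $\theta_r<\theta$ and $\theta_r\to\theta$.
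The point $0$ is periodic.
Writing $T_\delta^{N+pr}(0)=0$ as in~\eqref{e:iterate}, we have $|S|_2=1$, so $|\delta|_2<1$.
As $|s|_2=1$, it follows that $|T_\delta^l(1)|_2=1$ for all~$l$, and the orbit of $1$ avoids~$0$.
It remains to show that $1$ is not periodic for some~$r$.
Suppose that it is periodic for all~$r$.

With $S$ and $R$ now belonging to $T_\delta^N(0)$, the equation for $\theta_r$ reads
\[
(S+\kappa_r)(\theta_r-\theta)=-S\theta-2R.
\]
Under a contracting embedding, $S'$ and $R'$ stay bounded while $|\kappa_r'|\to\infty$.
Thus $\theta_r'\to\theta'$.
The image of the cycle of $1$ is then bounded independently of~$r$, since the conjugate branches are contractions.

In case~(a), use the embedding with $s'=1/s$.
The conjugate branches tend to $y\mapsto y/s+2$ and $y\mapsto\pm y/s$.
So the points of the cycle satisfy $|y'|\le2s/(s-1)+o(1)$, and after one more step $y'\ge-2/(s-1)-o(1)$.
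But the cycle contains $c_1=(1-\theta_r)/s$, and $c_1'\to-s<-2/(s-1)$.

In case~(b), list the cycle backwards as $1=y_{0,r},y_{1,r},\dots$.
Pass to a subsequence along which, for each~$l$, the branch used at $y_{l,r}$ is eventually constant.
Then $y_{l,r}$ is eventually a fixed affine function of~$\theta_r$, with coefficients in~$\Z[s]$ because $s$ is a unit.
Let $y_l\in[p]^{-1}\Z[s]$ be the value of this function at~$\theta$.
We have $y_0=1$ and $T_\theta(y_{l+1})=y_l$.
The sequence $(y_l)$ is bounded under every contracting embedding, since $y_{l,r}'\to y_l'$.
It is bounded under every expanding embedding, since there the inverse branches are contractions.
There are no other embeddings, so $y_{l+m}=y_l$ for some $l\ge0$ and $m\ge1$.
Applying $T_\theta^l$ gives $y_m=1$.
Now compare \eqref{e:iterate} at $(\theta_r,y_{m,r})$ and at $(\theta,y_m)$ for large~$r$:
\[
s^m(y_{m,r}-1)+\sigma S(\theta_r-\theta)=0.
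\]
The first term is at most~$0$, and the second is negative by~\eqref{e:S}.
This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:cubic}}
Lemmas~\ref{l:per} and~\ref{l:aper} give density in $\cP_3^+(\log s_n)$ for all~$n$, and in $\cP_3^-(\log s_n)$ for even~$n$.
Suppose that $s=e^h$ is not one of the~$s_n$, so that $2<s<3$.
If $s$ is not an algebraic integer, the isentrope contains no hyperbolic map, by Lemma~\ref{l:model}(ii).
Otherwise Lemma~\ref{l:nonunit} or Lemma~\ref{l:unit} provides a blocking zigzag, and Lemma~\ref{l:block} applies. \qed

\section{Blocking zigzags with more laps}\label{sec:large}

Let $s>3$ be an algebraic integer that is not a Pisot number.
Put $k=\lceil s\rceil\ge4$, and fix either sign.
For small $t=(t_2,\dots,t_{k-1})$ with $t_i\ge0$, let $T_t$ be the anchored zigzag with these defects and with $t_1=(k-s)/2-\|t\|$, where $\|t\|=t_2+\dots+t_{k-1}$.
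The numbers $b_j,c_i,v_i$ are affine functions of~$t$ with coefficients in~$\Q(s)$.
From $b_{j-1}+b_j=2v_j$ and the lengths of the laps, we get
\begin{equation}\label{e:speeds}
|v_1(t)-v_1(0)|=\|t\|,\quad|b_j(t)-b_j(0)|\le2\|t\|,\quad|c_i(t)-c_i(0)|\le2\|t\|/s.
\end{equation}

\subsection{Prescribing all but one critical itinerary}\label{sec:prescribe}
The map $T_0$ sends each of the laps $2,\dots,k-1$ in $I$ onto~$I$.
An open interval with at most two turning points has a monotone piece whose image is longer than the interval by a factor of at least $s/3$.
An interval with three turning points contains one of the laps just mentioned.
Consequently, \emph{for every open interval $J\subseteq I$ and all large~$l$, the map $T_0^l$ sends some open subinterval of $J$ monotonically onto $(0,1)$.}

Call $x\in(0,1)$ a \textbf{target} if its $T_0$-orbit meets a turning point, the first being~$c_2$.
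Targets are dense in~$I$.
Each continues to an affine function $x(t)$, with coefficients in~$\Q(s)$, that reaches $c_2(t)$ through the same laps for small~$t$.

For $2\le i<k$, let $z_i=T_0^2(v_i(0))\in\partial I$, and choose a target $x_i=z_i+\sigma_iu_i$, with $\sigma_i=\pm1$ and $u_i>0$ small.
If $N\ge2$ is even and $s^Nt_i$ is small, then $T_t^N(v_i)=z_i+\sigma_is^Nt_i$, through outer laps only.
For large even~$N$, the linear system
\begin{equation}\label{e:system}
z_i+\sigma_is^Nt_i=x_i(t)\qquad(2\le i<k)
\end{equation}
has a unique solution $t=t^{(N)}\in\Q(s)^{k-2}$, and $s^Nt_i^{(N)}\to u_i$.

The zigzag $T_{t^{(N)}}$ has positive defects, so it has property~(\ref{i:trap}) with $K$ slightly smaller than~$I$.
It has property~(\ref{i:land}) by construction.
Once $b_0$ and $b_{k-1}$ are fixed at their anchored values, the equations of property~(\ref{i:rigid}) reduce to~\eqref{e:system}.
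By uniqueness, that property holds too.
Only property~(\ref{i:free}) remains to be arranged.

\subsection{Reciprocal slopes}

\begin{lemma}\label{l:recip}
If $1/s$ is a conjugate of~$s$, then some $T_t$ is blocking.
\end{lemma}

\begin{proof}
Fix a large~$r$.
Choose $x_i$ so that its last $r$ steps before reaching $c_2$ use the branch~$B_i$.
The number of steps taken by $x_2$ can be any large integer.
Trying two consecutive values, we obtain $T=T_{t^{(N)}}$ for which the period $n$ of $c_2$ satisfies $|[n]|_2=1$.

First translate the coordinate so that $v_2=0$, and put $\mu=\max_i|v_i|_2>0$.
As $b_{j-1}+b_j=2v_j$, we have $|b_j-(-1)^jb_0|_2<\mu$ for all~$j$.
The equation $T^n(0)=0$ gives $|Sb_0|_2<\mu$, where $S=\sum_{l<n}\pm s^l$ satisfies $|S|_2=1$.
So $|b_j|_2<\mu$ for all~$j$.
Since $s$ is a unit, $T$ preserves the set $\{x\in\Q(s):|x|_2=\mu\}$.
The orbit of $v_i$ contains $0$ for $i\ge2$, so only $v_1$ can lie in this set, and it does.
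The orbit of $v_1$ therefore avoids~$0$, and hence avoids $c_2,\dots,c_{k-1}$.

Now translate so that $c_2=0$, which makes $b_1=b_2$.
Use the embedding with $s'=1/s$, and put $\nu=\max_j|b_j'|>0$.
Every point $y$ in the orbit of a critical value satisfies $|y'|\le\nu s/(s-1)$.
For each $i\ge2$, one such point has $B_i^r(y)=0$.
Hence $|b_i'|\le Cs^{-r}\nu$ for all $i\ge1$, with $C$ depending only on~$s$.
For large $r$, we get $\nu=|b_0'|$ and
\[
|c_1'|=\frac s2\,|b_1'-b_0'|\ge\frac s2\,(1-Cs^{-r})\,\nu>\frac{s}{s-1}\,\nu,
\]
because $s>3$.
So the orbit of $v_1$ avoids $c_1$ as well.
\end{proof}

\subsection{Non-reciprocal slopes}

\begin{lemma}\label{l:expand}
If $1/s$ is not a conjugate of~$s$, then some $T_t$ is blocking.
\end{lemma}

\begin{proof}
Assume that none is.
Then $v_1$ has a finite orbit under every map $T_{t^{(N)}}$ of Section~\ref{sec:prescribe}.
Two facts hold for every expanding embedding.
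First, if $t\in\Q(s)^{k-2}$ and $y$ has a finite $T_t$-orbit with itinerary~$\omega$, then $y\in\Q(s)$ and
\begin{equation}\label{e:conj}
y'=\langle\omega\rangle_{s',b'}.
\end{equation}
Second, applying the embedding to~\eqref{e:system} shows that $(s^Nt_i^{(N)})'\to u_i'$, and in particular $(t^{(N)})'\to0$.

We claim that $v_1$ has a finite orbit under~$T_0$.
Pass to a subsequence of $N$ along which its itineraries converge.
For each~$l$, the point $T_{t^{(N)}}^l(v_1)$ is eventually a fixed affine function of~$t^{(N)}$, with coefficients in~$\Q(s)$.
Its image under an expanding embedding thus converges to that of $T_0^l(v_1)$, and by~\eqref{e:conj} these limits are bounded independently of~$l$.
Under a contracting embedding, every forward orbit is bounded.
There are no other embeddings, and the orbit lies in $\frac12\Z[s]$, so the claim follows.

Let $\omega$ be the limit of the $T_0$-itineraries of points tending to $v_1(0)$ from the side of~$v_1(t)$.
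It is eventually periodic.
Put $D_l=T_t^l(v_1(t))-T_0^l(v_1(0))$, so that $|D_0|=\|t\|$.
By~\eqref{e:speeds}, the turning points move by less than~$\|t\|$.
Induction then shows the following, for as long as $|D_l|$ is below a fixed constant: the point $T_t^l(v_1(t))$ lies in lap~$\omega_l$, the number $D_{l+1}$ has the sign of $\epsilon_{\omega_l}D_l$, and
\[
(s-2)|D_l|\le|D_{l+1}|\le s|D_l|+2\|t\|.
\]
In particular, $(s-2)^l\|t\|\le|D_l|\le2s^l\|t\|$.

Choose an even $p$ such that $\omega_p\omega_{p+1}\cdots$ has period~$p$ and $\epsilon_{\omega_p}\cdots\epsilon_{\omega_{2p-1}}=1$.
Let $P(t)=\langle\omega_p\omega_{p+1}\cdots\rangle_{s,b(t)}$.
If $N$ is a positive multiple of~$p$ and $s^N\|t\|$ is below a fixed constant, then
\begin{equation}\label{e:linear}
T_t^N(v_1)=P(t)+s^N\sum_{i=2}^{k-1}\kappa_it_i,
\end{equation}
with $\kappa_i\in\Q(s)$ independent of~$N$.
The lower bound for $|D_N|$, applied on the coordinate axes, shows that every $\kappa_i$ is nonzero.

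As $s$ is not a Pisot number, there is an expanding embedding with $s'\ne s$; fix one.
For $x\in I$, put $\varphi(x)=\langle\zeta\rangle_{s',b(0)'}$, where $\zeta$ is a $T_0$-itinerary of~$x$.
By~\eqref{e:conj}, this equals $x'$ if $x$ has a finite orbit.
Every point with more than one itinerary has a finite orbit, so $\varphi$ is well defined.
Since limits of itineraries are itineraries, $\varphi$ is continuous.
For the same reason, if $y_N\in I$ has a finite $T_{t^{(N)}}$-orbit and $y_N\to y$, then $y_N'\to\varphi(y)$.
Applying this to~\eqref{e:linear} with $t=t^{(N)}$ gives
\[
\varphi\Big(P(0)+\sum_{i=2}^{k-1}\kappa_iu_i\Big)=P(0)'+\sum_{i=2}^{k-1}\kappa_i'\sigma_i\big(\varphi(z_i+\sigma_iu_i)-z_i\big).
\]
Targets are dense, so this identity holds for all small $u_i>0$.

The right side is a sum of functions of the separate variables, and there are at least two variables.
Hence, on some interval, small increments of $\varphi$ do not depend on the base point.
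Being continuous, $\varphi$ is affine there.
Some $T_0^l$ maps a subinterval monotonically onto $(0,1)$, and on this subinterval $\varphi\circ T_0^l$ differs from $\pm(s')^l\varphi$ by a constant.
So $\varphi$ is affine on~$I$.
It fixes $0$ and~$1$, and is thus the identity.
The relation $\varphi\circ T_0=\epsilon s'\varphi+b_0'$ on lap $0$ now gives $s'=s$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:pisot}}
Suppose that $s=e^h$ is not a Pisot number.
By Lemma~\ref{l:model}(ii), we may assume that it is an algebraic integer.
The numbers $s_n$ are Pisot numbers~\cite{Br}, and so is~$3$.
If $s<3$, Lemmas~\ref{l:nonunit} and~\ref{l:unit} give a blocking zigzag with three laps and sign~$+$.
If $s>3$, Lemmas~\ref{l:recip} and~\ref{l:expand} give blocking zigzags of both signs with $\lceil s\rceil\le d$ laps.
In either case, Lemma~\ref{l:block} shows that hyperbolic maps are not dense in $\cP_d^\epsilon(h)$. \qed

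\section{Isentropes and matching}\label{sec:earlier}

The closest earlier work is Kozlovski's~\cite{K}.
He reduces his conjecture to a problem about maps of constant slope, using the obstruction behind Lemma~\ref{l:block}: a map with all but one critical point attracted cannot be approximated by hyperbolic maps of the same entropy, provided that a nondegeneracy condition holds.
He verifies that condition for entropy above $\log3$, and he shows that a cubic isentrope can contain hyperbolic maps of infinitely many combinatorial types.
What remained open was whether a given isentrope contains an obstructed map.
Sections~\ref{sec:three} and~\ref{sec:large} construct such maps, and Section~\ref{sec:merge} proves density in isentropes that contain none.

The merging of critical orbits in Lemma~\ref{l:merge} is known as \emph{matching} in the theory of the maps $\beta x+\alpha\bmod1$; see~\cite{BCK}.
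The $s_n$ are generalized multinacci numbers.
Matching for such slopes is studied in \cite{SLD,DaH}, and for negative slopes in~\cite{HLS}.
Lemma~\ref{l:merge}(i) is a continuous counterpart of those identities.

Proving that an orbit is finite by bounding its conjugates is a standard device for $\beta$-expansions~\cite{Sc}, and was used for continuous maps of constant slope by Thurston~\cite{T}.
In Lemmas~\ref{l:unit}, \ref{l:recip} and~\ref{l:expand}, the critical itineraries are chosen so as to prescribe conjugates of the parameter as well.

\end{document}
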